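\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumitem,hyperref}

\title{Weyl laws for the Ruelle resonances of hyperbolic surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}
\maketitle

\begin{abstract}
We prove that a typical $\sigma$-Gevrey Anosov diffeomorphism of the two-dimensional torus has $|\log r|^{2+(\sigma-1)D+o(1)}$ Ruelle resonances of modulus at least $r$, where $D$ is the largest Hausdorff dimension of an ergodic invariant measure. The upper bound holds without exception, on every basic set of a Gevrey surface diffeomorphism. In any dimension $d$, the exponent $\sigma d$ in a bound of Jézéquel is attained for some weight if and only if the Anosov diffeomorphism preserves a volume. In classes slightly larger than the Gevrey classes, we find an equivalent for the logarithm of the modulus of the $n$th resonance of a typical area-preserving Anosov diffeomorphism. The constant in this Weyl law is half the metric entropy.
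\end{abstract}

\section{Introduction}

The Ruelle resonances of a hyperbolic diffeomorphism are the rates that appear in the asymptotic expansion of its correlations. They are the eigenvalues of an operator that is far from normal, which makes them hard to count. Singular values give upper bounds, but the eigenvalues can be much smaller: a hyperbolic automorphism of the torus has a single resonance. An analogue of Weyl's law can therefore hold only for typical systems. In this paper we prove laws of this kind and identify the dynamical invariants that govern them.

\subsection{Resonances and their counting function}

Let $F$ be a $C^\infty$ diffeomorphism of a closed connected real-analytic manifold $M$ of dimension $d$. By a \emph{basic set} we mean an infinite, compact, locally maximal and topologically mixing hyperbolic set. Let $\Lambda$ be a basic set, or all of $M$ if $F$ is Anosov. For a smooth weight $w$, the dynamical determinant
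\begin{equation}\label{eq:det}
d_{F,w}(z)=\exp\Bigg(-\sum_{n\ge1}\frac{z^n}{n}\sum_{\substack{x\in\Lambda\\F^nx=x}}\frac{\prod_{k=0}^{n-1}w(F^kx)}{|\det(I-D_xF^n)|}\Bigg)=\sum_{n\ge0}a_n(F,w)z^n
\end{equation}
is entire. The inverses of its zeros are the Ruelle resonances of the Koopman operator $u\mapsto w\cdot u\circ F$ on $\Lambda$ \cite{Ki,BT}. We list them with multiplicity as $|\lambda_1|\ge|\lambda_2|\ge\dots$, completing by zeros if the list is finite, and we put
\[
N_{F,w}(r)=\#\set{n:|\lambda_n|\ge r}.
\]

For Anosov diffeomorphisms, Jézéquel \cite{J3} proved that $N_{F,w}(r)=\mathcal O(|\log r|^d)$ when $F$ and $w$ are real-analytic. When they are $\sigma$-Gevrey he obtained, improving on \cite{J1},
\begin{equation}\label{eq:jez}
N_{F,w}(r)=\mathcal O(|\log r|^{\sigma d}).
\end{equation}
He recently proved the corresponding bound for flows \cite{J4}, and treated expanding circle maps in larger classes in \cite{J2}. The exponent $\sigma d$ is the one predicted by a phase space volume, and it does not depend on the dynamics.

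Less is known about lower bounds. Some analytic maps have explicit spectra \cite{SBJ}. Following \cite{Ch,BN}, it is shown in \cite{J3} that the exponent $d$ is reached along a sequence of values of $r$ in two situations: for a dense set of analytic Anosov maps of $\T^2$, and for generic weights when the data belong to all Gevrey classes. As far as we know, the optimality of \eqref{eq:jez} was open for every $\sigma>1$.

\subsection{Main results}

When $d=2$, define
\begin{equation}\label{eq:D}
D=D(F,\Lambda)=\max_\nu\ h(\nu)\Big(\frac1{\chi_u(\nu)}+\frac1{\chi_s(\nu)}\Big).
\end{equation}
Here $\nu$ runs over the invariant probability measures on $\Lambda$, $h(\nu)$ is the entropy, and $\chi_u(\nu)>0>-\chi_s(\nu)$ are the integrated Lyapunov exponents. By \cite{Y1,BW}, $D$ is the largest Hausdorff dimension of an ergodic measure on $\Lambda$. Throughout, $\sigma>1$.

\begin{thm}\label{thm:upper}
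Let $\Lambda$ be a basic set of a $\sigma$-Gevrey diffeomorphism $F$ of a surface. For every $\sigma$-Gevrey weight $w$,
\[
\limsup_{r\to0}\frac{\log N_{F,w}(r)}{\log|\log r|}\le 2+(\sigma-1)D.
\]
\end{thm}

Our main result is that this is the true exponent. For $k\in\Z^2$, let $e_k(x)=\cos(2\pi k\cdot x)+\sin(2\pi k\cdot x)$. These functions form an orthonormal basis of $L^2(\T^2)$.

\begin{thm}\label{thm:map}
Let $F_0$ be a real-analytic Anosov diffeomorphism of $\T^2$ and let $\eta_0>0$ be small enough. Consider the $\sigma$-Gevrey Anosov diffeomorphism
\begin{equation}\label{eq:randomF}
F=F_0+\eta_0\sum_{k\in\Z^2}e^{-|k|^{1/\sigma}}e_k\,t_k,
\end{equation}
where the $t_k$ are independent and uniform in $[-1,1]^2$. Almost surely,
\[
\lim_{r\to0}\frac{\log N_{F,1}(r)}{\log|\log r|}=2+(\sigma-1)D(F,\T^2).
\]
\end{thm}

\begin{remark}
By a volume (or an area) we mean a measure with a continuous positive density. One has $D<2$ unless $\Lambda=M$ and $F$ preserves an area; see \S\ref{ss:diss}. So Theorem \ref{thm:map} is a fractal Weyl law, although the hyperbolic set is the whole torus. For horseshoes too, $D$ is in general smaller than the Hausdorff dimension of $\Lambda$ \cite{MM}.
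\end{remark}

One can also fix the map and let the weight vary. In the next statements, ``almost every positive weight'' refers to explicit random perturbations of an arbitrary positive weight of the same regularity (Definition \ref{def:ae}).

\begin{thm}\label{thm:weight}
In the setting of Theorem \ref{thm:upper}, the limit exists and equals $2+(\sigma-1)D$ for almost every positive weight.
\end{thm}

The optimality of \eqref{eq:jez} can be decided in every dimension.

\begin{thm}\label{thm:volume}
Let $F$ be a $\sigma$-Gevrey Anosov diffeomorphism in dimension $d$.
\begin{enumerate}[label=(\roman*)]
\item If $F$ preserves a volume, then $N_{F,w}(r)=|\log r|^{\sigma d+o(1)}$ for almost every positive weight.
\item Otherwise, there is $c>0$ such that $N_{F,w}(r)=\mathcal O(|\log r|^{\sigma d-c})$ for every $\sigma$-Gevrey weight.
\end{enumerate}
\end{thm}

Just beyond Gevrey regularity, we also find the leading constant. Call \emph{scale} a function $\mu(t)=\exp\int_1^t\rho(s)\,\mathrm ds/s$ on $[1,\infty)$, where $\rho$ is continuous and nondecreasing, $\rho(1)>1$, and
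\[
\rho(2t)\sim\rho(t),\qquad \rho(t)\le(\log t)^{\mathcal O(1)}\qquad(t\to\infty).
\]
A smooth function or map is of class $\mathcal C^\mu$ if, in analytic charts, its derivatives of order $k\ge1$ are locally bounded by $(C\mu(k))^k$. The $\sigma$-Gevrey class corresponds to $\rho\equiv\sigma$. For $\upsilon>1$, the function $\exp((\log t)^\upsilon)$ is proportional to a scale for large $t$, with $\rho(t)=\upsilon(\log t)^{\upsilon-1}$.

If $F$ preserves an area, then $D$ is the Hausdorff dimension of $\Lambda$, and a unique measure attains the maximum in \eqref{eq:D}. We write $h$ for its entropy. When $\Lambda=M$, this measure is the normalized area.

\begin{thm}\label{thm:weyl}
Assume that $\rho(t)/\log\log t\to\infty$. Let $\Lambda$ be a basic set of an area-preserving $\mathcal C^\mu$ diffeomorphism of a surface, and put $W(t)=t^{2-D}\mu(t)^D$. For every weight of class $\mathcal C^\mu$,
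\[
\liminf_{n\to\infty}\frac{-\log|\lambda_n|}{W^{-1}(n)}\ge\frac hD.
\]
For almost every positive weight, the limit exists and equals $h/D$.
\end{thm}

\begin{thm}\label{thm:weylmap}
Assume that $\rho(t)/\log t\to\infty$. Let $F_0$ be a $\mathcal C^\mu$ Anosov diffeomorphism of $\T^2$ preserving the Lebesgue measure. Let $\Phi$ be the random area-preserving $\mathcal C^\mu$ diffeomorphism, arbitrarily close to the identity, defined in \S\ref{ss:ham}. Almost surely, the resonances of $F=\Phi\circ F_0$ for the weight $w=1$ satisfy
\[
\log|\lambda_n|\underset{n\to\infty}{\sim}-\frac{h(F)}2\,\mu^{-1}(\sqrt n),
\]
where $h(F)$ is the entropy of $F$ with respect to the Lebesgue measure.
\end{thm}

For instance, $\mu(t)=\exp((\log t)^\upsilon)$ with $\upsilon>2$ gives
\[
\log|\lambda_n|\sim-\tfrac12h(F)\exp\big((\tfrac12\log n)^{1/\upsilon}\big).
\]
So the tail of the Ruelle spectrum determines the metric entropy.

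\begin{remark}
In Gevrey regularity we obtain the exponent but not a leading constant. The existence of such a constant, there or in the analytic class, is left open.
\end{remark}

Let us describe the proofs. Resonances of size $e^{-cj}$ are governed by the first $j$ derivatives of the data. At this order, a $\mathcal C^\mu$ function behaves like an analytic function on cells of size $\delta=j/\mu(j)$, and each cell accounts for about $j^d$ resonances. Cells that shrink with the spectral parameter were used by Guillopé, Lin and Zworski \cite{GLZ}. Counting all of them would give a bound involving the dimension of $\Lambda$, in the spirit of the fractal upper bounds that go back to Sjöstrand \cite{Sj1} (see \cite{AFW,FT} for Ruelle resonances at high frequency). The point here is that a determinant is a sum over \emph{disjoint} cycles of states. It is therefore enough to count the cells of a set in which every orbit spends a fixed proportion of its time, and we find such a set with $\delta^{-D-\epsilon}$ cells. The frequency analysis is a quantitative form of the cone arguments of \cite{Ki,BT,FRS}.

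For lower bounds, we show that a coefficient $a_n$ is large for one perturbation, and we pass to most perturbations with a Remez inequality. The second step replaces the potential theory of \cite{Ch,BN,J3}; see also \cite{Sj2} for random perturbations in scattering theory. For the first step we isolate many periodic orbits at once. The idea of isolating a single orbit by the support of the weight comes from \cite[Appendix B]{J3}. Theorem \ref{thm:map} needs another argument, because $a_n$ is not polynomial in the map. There we exhibit a combination of $n$th derivatives of $a_n$ that is a sum of squares over periodic configurations.

\subsection{Structure of the paper}

In \S\ref{s:gen}, we collect the tools that we need. The upper bounds are proved in \S\ref{s:upper}. In \S\ref{s:weights}, we construct families of periodic orbits and complete the proofs of Theorems \ref{thm:weight}, \ref{thm:volume} and \ref{thm:weyl}. Theorems \ref{thm:map} and \ref{thm:weylmap} are proved in \S\ref{s:maps}. Appendix \ref{s:app} contains estimates on derivatives of high order.

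\section{Generalities}\label{s:gen}

The large parameter in all the proofs is an integer $j$. The constants $C,c>0$ do not depend on $j$ and may change from line to line. Estimates are claimed for $j$ large once the other parameters are fixed. We write $A\ll B$ for $A=o(B)$.

\subsection{Scales and cut-off functions}

Fix a scale $\mu$. The function $\mu(t)/t^{\rho(1)}$ is nondecreasing and, for fixed $A>0$,
\begin{equation}\label{eq:scale}
\log\mu(t)\le(\log t)^{\mathcal O(1)},\qquad \rho(t)\ll\log\mu(t),\qquad \log\frac{\mu(At)}{\mu(t)}=(\log A+o(1))\rho(t).
\end{equation}
We use the notation
\[
K=\mu(j),\qquad\delta=j/K,\qquad\ell=\log(1/\delta),\qquad\omega_j=\exp\big(-j\rho(j)/e-\sqrt j\big).
\]
Thus $\ell\asymp\log K$, $\rho(j)\ll\ell$ and $\log\ell=\mathcal O(\log\log j)$. In the Gevrey case, $\delta=j^{1-\sigma}$.

Let $(x_a)_{a\in A_j}$ be a maximal $\delta$-separated subset of $\Lambda$. To each $a$, attach a chart from a fixed finite analytic atlas that contains a ball of fixed size around $x_a$. There is a function $\theta_a$ with values in $[0,1]$, equal to $1$ on $B(x_a,2\delta)$ and supported in $B(x_a,3\delta)$, such that
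\begin{equation}\label{eq:cutoff}
|\partial^\beta\theta_a|\le\big(C\mu(\max(j,|\beta|))\big)^{|\beta|}.
\end{equation}
Indeed, \cite[Theorem 1.4.2]{Ho} gives cut-off functions whose $k$th derivatives are bounded by $C^k/(d_1\cdots d_k)$, for any nonincreasing positive sequence whose sum is smaller than the margin. We take $d_k=c/\mu(\max(j,k))$, whose sum is at most $Cc\delta$.

For $k\le j$ we have $k\log(\mu(j)/\mu(k))\le\rho(j)k\log(j/k)\le j\rho(j)/e$. Hence
\begin{equation}\label{eq:amplitude}
\omega_j|\partial^\beta\theta_a|\le e^{-\sqrt j}(C\mu(k))^k\qquad\text{for }|\beta|=k\ge1.
\end{equation}

\begin{definition}\label{def:ae}
Let $w_0>0$ be of class $\mathcal C^\mu$ and put
\begin{equation}\label{eq:randomw}
w=w_0+\sum_{j\ge j_0}\omega_j\sum_{a\in A_j}t_{j,a}\theta_a,
\end{equation}
where the $t_{j,a}$ are independent and uniform in $[-1,1]$. By \eqref{eq:amplitude} and bounded overlap, $w$ is $\mathcal C^\mu$, and $w\ge w_0/2$ if $j_0$ is large. A property holds \emph{for almost every positive weight} if it holds almost surely for every $w_0$ and every large $j_0$.
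\end{definition}

\subsection{Gibbs measures}

We refer to \cite{Bo,KH} for hyperbolic dynamics. Choose an adapted metric, so that the Hölder functions $\phi_u=\log|\det DF|_{E_u}|$ and $\phi_s=-\log|\det DF|_{E_s}|$ are positive on $\Lambda$. We write $S_m$ for Birkhoff sums and $P$ for the pressure. The \emph{closing lemma} says that a periodic $r$-pseudo-orbit in $\Lambda$, with $r$ small, lies within $Cr$ of a periodic orbit in $\Lambda$. For Anosov maps, this constant and the expansivity constant are locally uniform in the $C^1$ topology.

Let $\Lambda$ be a basic set and $\varphi$ a Hölder function with $P(\varphi)=0$. Its Gibbs measure $\nu$ has the following properties.
\begin{enumerate}[label=(G\arabic*)]
\item The Bowen ball of length $m$ and fixed small radius at $x\in\Lambda$ has measure $\asymp e^{S_m\varphi(x)}$.
\item The sums $\sum_{F^mx=x}e^{S_m\varphi(x)}$ are bounded, and bounded below for large $m$.
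\item For $f$ continuous and $\epsilon>0$, we have $\nu\{|S_mf/m-\int f\,\mathrm d\nu|\ge\epsilon\}\le Ce^{-cm}$ \cite{Y2}.
\end{enumerate}

Assume that $d=2$. For $\vartheta\in[0,1]$, put $\phi_\vartheta=\vartheta^2\phi_u+(1-\vartheta)^2\phi_s$. For $X,Y>0$,
\begin{equation}\label{eq:harmonic}
\min_{\vartheta\in[0,1]}\big(\vartheta^2X+(1-\vartheta)^2Y\big)=\frac{XY}{X+Y}.
\end{equation}
So $D=\max_\vartheta D_\vartheta$, where $D_\vartheta=\max_\nu h(\nu)/\int\phi_\vartheta\,\mathrm d\nu$ is the root of $P(-D_\vartheta\phi_\vartheta)=0$ and depends continuously on $\vartheta$. Hence
\begin{equation}\label{eq:pressure}
P(-D\phi_\vartheta)\le0\quad\text{for all }\vartheta\in[0,1],
\end{equation}
with equality for some $\vartheta$. For this value, put $\varphi=-D\phi_\vartheta<0$. \emph{From now on, $\nu$ is the Gibbs measure of $\varphi$.} It attains the maximum in \eqref{eq:D}.

For $x\in\Lambda$ and $r$ small, let $n_\pm=n_\pm(x,r)$ be the least integers such that
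\[
S_{n_+}\phi_u(x)\ge|\log r|,\qquad S_{n_-}\phi_s(F^{-n_-}x)\ge|\log r|.
\]
The stable and unstable leaves are curves. By bounded distortion, the Bowen ball at $x$ for the times $[-n_-,n_+]$ is thus comparable to $B(x,r)\cap\Lambda$, and
\begin{equation}\label{eq:ball}
\nu(B(x,r))\asymp\exp\big(S_{n_+}\varphi(x)+S_{n_-}\varphi(F^{-n_-}x)\big).
\end{equation}
If $F$ preserves an area, then $\phi_s$ is cohomologous to $\phi_u$, and $\vartheta=1/2$. With $\chi=\chi_u(\nu)$, we get
\begin{equation}\label{eq:ahlfors}
\nu(B(x,r))\asymp r^D,\qquad h=D\chi/2.
\end{equation}

If $F$ is a volume-preserving Anosov map in dimension $d$, then $M$ is a basic set. In that case we put $D=d$ and $\varphi=-\phi_u$, so that $\nu$ is the normalized volume.

\subsection{Polynomials in many variables}

The Remez inequality of Brudnyi and Ganzburg \cite{BG} states that, for a real polynomial $P$ of degree at most $m$, a convex body $V\subset\mathbb R^k$ and a measurable set $E\subset V$ of positive measure,
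\begin{equation}\label{eq:remez}
\sup_V|P|\le(4k|V|/|E|)^m\sup_E|P|.
\end{equation}

\begin{lemma}\label{lem:poly}
Let $P$ be a real polynomial of degree at most $m$ in $k$ variables, and let $\|P\|$ be its maximum modulus on $[-1,1]^k$. Its coefficients are bounded by $(12k)^m\|P\|$. If $t$ is uniform in $[-1,1]^k$ and $0<s<1$, then $|P(t)|\ge(s/4k)^m\|P\|$ with probability at least $1-s$.
\end{lemma}

\begin{proof}
Expand $P$ in products of Chebyshev polynomials. There are at most $(2k)^m$ of them. Each comes with a factor bounded by $2^m\|P\|$ and has coefficients bounded by $3^m$. The second claim follows from \eqref{eq:remez}.
\end{proof}

\section{Upper bounds}\label{s:upper}

In this section $F$ and $w$ are $\mathcal C^\mu$. The dimension is arbitrary unless we say otherwise.

\subsection{A matrix for the Koopman operator}

Order $A_j$ and put $\zeta_a=\theta_a\prod_{b<a}(1-\theta_b)$. These functions satisfy \eqref{eq:cutoff}, and their sum is $1$ near $\Lambda$. Let $\tilde\theta_a$ satisfy \eqref{eq:cutoff}, be equal to $1$ on $B(x_a,3\delta)$ and be supported in $B(x_a,4\delta)$. Fix $C_1$ such that the last ball has diameter at most $C_1\delta/2$ in its chart.

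A \emph{state} is a pair $\alpha=(a,\xi)$ with $a\in A_j$ and $\xi\in\frac{2\pi}{C_1\delta}\Z^d$. We view $\xi$ as a covector at $x_a$. Using the chart of $a$ for $x$ and that of $a'$ for $Fx$, define
\[
\mathsf L(\alpha,\alpha')=(C_1\delta)^{-d}\int\zeta_a(x)w(x)\tilde\theta_{a'}(Fx)\,e^{\mathrm i(\xi'\cdot Fx-\xi\cdot x)}\,\mathrm dx.
\]
We have $|\mathsf L|\le C$, and the entry vanishes unless $\dist(Fx_a,x_{a'})\le C\delta$. A \emph{cycle} of length $n$ is a sequence $\alpha_i=(a_i,\xi_i)$, indexed by $\Z/n\Z$, such that all the $\mathsf L(\alpha_i,\alpha_{i+1})$ are non-zero. The points $x_{a_i}$ then lie within $C\delta$ of a periodic orbit in $\Lambda$.

Write $T^*_\Lambda M=E_+^*\oplus E_-^*$, where $\mathcal F={}^tDF^{-1}$ expands $E_+^*$ and contracts $E_-^*$. Fix continuous norms on these bundles and a continuous function $\psi>0$ on $\Lambda$ such that, for non-zero covectors at $x$,
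\begin{equation}\label{eq:psi}
|\mathcal F\xi_+|>e^{\psi(x)}|\xi_+|,\qquad|\mathcal F\xi_-|<e^{-\psi(x)}|\xi_-|.
\end{equation}
Put $\|\xi\|=\max(|\xi_+|,|\xi_-|)$. The \emph{height} of a state is $u(\alpha)=\log^+(\|\xi\|/K)$. Since $K\delta=j$, for each $a$ there are at most $Cj^de^{du}$ states of height at most $u$.

The following non-stationary phase estimate is proved in Appendix \ref{s:app}.

\begin{lemma}\label{lem:phase}
For every $\kappa>0$, there is $C_0>1$ with the following property. Assume that $U=\max(u(\alpha),u(\alpha'))>0$ and that, in the charts,
\begin{equation}\label{eq:jump}
|\xi-{}^tD_{x_a}F\,\xi'|\ge\kappa\max(|\xi|,|\xi'|).
\end{equation}
Then $|\mathsf L(\alpha,\alpha')|\le e^{-\Omega(U)}$, where $\Omega(U)=\sup_{k\ge j}k\big(U-\log(C_0\mu(k)/K)\big)$, the supremum being over integers.
\end{lemma}

Hyperbolicity forces a cycle that reaches large heights to make jumps of the form \eqref{eq:jump}. The next lemma measures what these jumps cost.

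\begin{lemma}\label{lem:cycle}
Let $\epsilon\in(0,1/2)$. There is $U_0>0$ such that one can attach to each cycle a number $\mathcal G\ge0$ with $\prod_i|\mathsf L(\alpha_i,\alpha_{i+1})|\le C^ne^{-\mathcal G}$ and the following properties, where $u_i=u(\alpha_i)$. For all fixed $A,\eta>0$ and $j$ large,
\begin{enumerate}[label=(\roman*)]
\item $\mathcal G\ge(1-\epsilon)\frac j2\sum_{u_i\ge U_0}\psi(x_{a_i})$;
\item $\mathcal G\ge Aj\,\#\set{i:u_i\ge\eta\ell}$;
\item $\mathcal G\ge A\sum_{u_i\ge U_0}u_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Say that a state has type $+$ if $|\xi_+|\ge|\xi_-|$, and type $-$ otherwise. By \eqref{eq:psi}, homogeneity and compactness, we can fix $\kappa$ so small that the following holds at every step $(\alpha,\alpha')$ of a cycle where \eqref{eq:jump} fails.
\begin{itemize}
\item If $\alpha$ has type $+$, then so does $\alpha'$, and $\|\xi'\|\ge e^{\psi(x_a)}\|\xi\|$.
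\item If $\alpha'$ has type $-$, then so does $\alpha$, and $\|\xi\|\ge e^{\psi(x_a)}\|\xi'\|$.
\end{itemize}
Call \emph{jump} a step that satisfies \eqref{eq:jump} and whose height $U=\max(u(\alpha),u(\alpha'))$ is at least $U_0$. Let $\mathcal G$ be the sum of $\Omega(U)$ over the jumps. The bound on the product follows from Lemma \ref{lem:phase}.

Let $u_i\ge U_0$. If $\alpha_i$ has type $+$, the height increases along the cycle from $i$ on until a jump occurs. A jump must occur, since the cycle is periodic. We assign $i$ to the first one. If $\alpha_i$ has type $-$, we argue backwards and assign $i$ to the last jump before it.

Consider the indices assigned to a jump of height $U$. They form two intervals, one on each side of the jump. Their heights are at most $U$, and the sum of the $\psi(x_{a_i})$ over each interval is at most $U+\max\psi$. In particular there are at most $CU$ such indices. It is thus enough to prove, for every fixed $A'\ge1$ and all $U\ge U_0$, that
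\begin{gather*}
\Omega(U)\ge(1-\epsilon)j(U+\max\psi),\\
\Omega(U)\ge A'jU\quad\text{if }U\ge\eta\ell,\qquad\qquad\Omega(U)\ge A'U^2.
\end{gather*}
For the first inequality, take $k=j$ and $U_0$ large. For the second, take $k=\lceil2A'j\rceil$; then $\log(C_0\mu(k)/K)=\mathcal O(\rho(j))\ll\ell$ by \eqref{eq:scale}. The third follows from the first if $2A'U\le j$. Otherwise, take $k=\lceil2A'U\rceil$ and use $\log\mu(k)\ll k$.
\end{proof}

\begin{lemma}\label{lem:fredholm}
We have $a_n(F,w)=(-1)^n\sum_{\#S=n}\det(\mathsf L(\alpha,\alpha'))_{\alpha,\alpha'\in S}$, where $S$ runs over sets of states.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cycle}(iii), the sum of $\prod_i\mathsf L(\alpha_i,\alpha_{i+1})$ over the cycles of length $n$ converges absolutely. Call it $\tau_n$. Let $f\in C_c^\infty(\mathbb R^d)$ have integral $1$, put $f_R=R^df(R\,\cdot)$, and insert the factor $\prod_i\hat f(\xi_i/R)$ in the sum. Poisson summation and dominated convergence give
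\[
\tau_n=\lim_{R\to\infty}\sum_{a_1,\dots,a_n}\int\prod_i\zeta_{a_i}(x_i)w(x_i)\tilde\theta_{a_{i+1}}(Fx_i)f_R(Fx_i-x_{i+1})\,\mathrm dx.
\]
The zeros of $x\mapsto(Fx_i-x_{i+1})_i$ in the support are periodic orbits, which lie in $\Lambda$ by local maximality. The Jacobian there has modulus $|\det(I-D_{x_1}F^n)|\neq0$. So $\tau_n$ is the inner sum in \eqref{eq:det}. Expanding the exponential in \eqref{eq:det}, we find
\begin{equation}\label{eq:newton}
a_n=\frac{(-1)^n}{n!}\sum_{\pi\in\mathfrak S_n}\sgn(\pi)\prod_{\mathfrak c\text{ cycle of }\pi}\tau_{|\mathfrak c|}.
\end{equation}
The sum over $\pi$ equals $\sum_{\alpha_1,\dots,\alpha_n}\det(\mathsf L(\alpha_i,\alpha_k))_{i,k}$, and the terms with a repeated state vanish.
\end{proof}

\subsection{A counting principle}

If $\mathcal X$ is a set of states, we write $n_{\mathcal X}$ for the number of indices of a cycle at which $\alpha_i\in\mathcal X$.

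\begin{proposition}\label{prop:count}
Fix $\tau,B>0$. Assume that for each large $j$ there is a finite set $\mathcal X$ of states such that every cycle satisfies $\mathcal G\ge j(\tau n-Bn_{\mathcal X})$. Then, for $0<\tau'<\tau$,
\[
\sup_{|z|\le e^{\tau'j}}\log|d_{F,w}(z)|\le Cj(1+\#\mathcal X),\qquad N_{F,w}(e^{-\tau'j})\le C(1+\#\mathcal X).
\]
\end{proposition}

\begin{proof}
Take a convex combination of the hypothesis and of Lemma \ref{lem:cycle}(iii), giving the latter a small coefficient and a large $A$. For $|z|\le e^{\tau'j}$ and every cycle, we get
\[
|z|^n\prod_i|\mathsf L(\alpha_i,\alpha_{i+1})|\le\prod_i\varpi(\alpha_i),\qquad\varpi(\alpha)=C\exp\big(-cj+Bj\mathbf 1_{\mathcal X}(\alpha)-3du(\alpha)\big).
\]
Number the states $1,2,\dots$ by nondecreasing height. The rank $\mathfrak r(\alpha)$ of $\alpha$ is at most $CK^de^{du(\alpha)}$. For any set $S$ of $n$ states, we have $n!\le\prod_{\alpha\in S}\mathfrak r(\alpha)$. Expand each determinant in Lemma \ref{lem:fredholm} over permutations, and split these into cycles. This gives
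\[
|d_{F,w}(z)|\le\prod_\alpha\big(1+\mathfrak r(\alpha)\varpi(\alpha)\big).
\]
Each state in $\mathcal X$ contributes a factor at most $e^{Cj}$. The sum of $\mathfrak r\varpi$ over the other states is at most $Ce^{-cj}K^{2d}\le1$. This proves the first bound. The second follows from Jensen's formula and the first bound for an exponent in $(\tau',\tau)$.
\end{proof}

\begin{corollary}\label{cor:bottleneck}
Assume that for each large $j$ there is a set $\mathcal B\subset\Lambda$, covered by $V$ balls of radius $\delta$, that contains a proportion at least $c_0>0$ of the points of every periodic orbit in $\Lambda$, with $c_0$ independent of $j$. Then $N_{F,w}(e^{-cj})\le Cj^dV$.
\end{corollary}

\begin{proof}
Let $\mathcal X$ be the set of states of height less than $U_0$ such that $\dist(x_a,\mathcal B)\le C\delta$. Then $\#\mathcal X\le Cj^dV$. By the closing lemma, a cycle has at least $c_0n-n_{\mathcal X}$ indices with $u_i\ge U_0$. Apply Lemma \ref{lem:cycle}(i) and Proposition \ref{prop:count}.
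\end{proof}

The choice $\mathcal B=\Lambda$ gives $N_{F,w}(e^{-cj})\le C\mu(j)^d$, which recovers \eqref{eq:jez}. It also shows that $d_{F,w}$ has order zero. Hence $d_{F,w}(z)=\prod_n(1-\lambda_nz)$ and $N_{F,w}(r)\le r^{-o(1)}$. We record a consequence that will be used for all our lower bounds.

\begin{lemma}\label{lem:coefficient}
Fix $F$, $w$ and $\epsilon\in(0,1]$. There is $c>0$ such that, for $T$ large and $n\ge1$, the inequality $|a_n(F,w)|\ge e^{-nT}$ implies $N_{F,w}(e^{-(1+2\epsilon)T})\ge cn$.
\end{lemma}

\begin{proof}
Put $R=e^{(1+\epsilon)T}$ and $r=e^{-(1+2\epsilon)T}$. Then
\[
\epsilon Tn\le\log(|a_n|R^n)\le\sum_i\log(1+R|\lambda_i|)\le CT\,N_{F,w}(r)+R\sum_{|\lambda_i|<r}|\lambda_i|.
\]
The last term is at most $Rr^{1-o(1)}\le1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:upper}}

Since $\delta=j^{1-\sigma}$, the theorem follows from Corollary \ref{cor:bottleneck} and the next lemma. The choice of times in its proof is in the spirit of Pliss's lemma.

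\begin{lemma}
Let $d=2$ and $\epsilon>0$. The hypothesis of Corollary \ref{cor:bottleneck} holds with $V\le\delta^{-D(1+2\epsilon)}$.
\end{lemma}

\begin{proof}
With $n_\pm=n_\pm(x,\delta)$, put
\[
R_+(x)=\ell^{-1}S_{n_+}\phi_s(x),\qquad R_-(x)=\ell^{-1}S_{n_-}\phi_u(F^{-n_-}x).
\]
These functions lie in $[1/C,C]$ and change by $\mathcal O(1/\ell)$ when $x$ is replaced by $Fx$. We take $\mathcal B=\set{R_+R_-\le1+\epsilon}$.

We first cover $\mathcal B$. Fix a Markov partition. By \eqref{eq:pressure}, the sum of $e^{-DS_m\phi_\vartheta}$ over the cylinders of length $m$ is at most $e^{o(m)}$, uniformly in $\vartheta$. By \eqref{eq:harmonic}, at most $\exp(DXY/(X+Y)+o(m))$ of these cylinders contain a point where $S_m\phi_u\le X$ and $S_m\phi_s\le Y$.

Split $\mathcal B$ into $\mathcal O(\ell^4)$ pieces according to $n_\pm$ and the integer parts of $\ell R_\pm$. On each piece, apply this count to the future and to the past. The piece meets at most $e^{D\ell E+o(\ell)}$ cylinders for the times $[-n_-,n_+)$, where
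\[
E=\frac{R_+}{1+R_+}+\frac{R_-}{1+R_-}=1+\frac{R_+R_--1}{(1+R_+)(1+R_-)}\le1+\epsilon.
\]
These cylinders have diameter at most $C\delta$, which gives the bound on $V$.

We now show that every orbit visits $\mathcal B$ often. Let $x\in\Lambda$. Let $(X_k)$ and $(Y_k)$, $k\in\Z$, be sequences with increments $X_{k+1}-X_k=\phi_u(F^kx)$ and $Y_{k+1}-Y_k=\phi_s(F^kx)$. Fix a small $\eta>0$. Given $k_0$, let $k$ maximize $Y_k-\eta(X_k-X_{k_0})^2/\ell$. Then $|k-k_0|\le C\ell/\eta$. With $\kappa=2\eta(X_k-X_{k_0})/\ell$, we have
\[
Y_l-Y_k\le\kappa(X_l-X_k)+\eta(X_l-X_k)^2/\ell\qquad\text{for all }l\in\Z.
\]
Put $y=F^kx$. The choice $l=k+n_+(y,\delta)$ gives $R_+(y)\le\kappa+C\eta$. The choice $l=k-n_-(y,\delta)$ gives $1/R_-(y)\ge\kappa-C\eta$. Hence $R_+(y)R_-(y)\le1+C\eta$. The same bound, with a larger $C$, holds at $F^iy$ for $0\le i\le\eta\ell$. If $\eta$ is small, these points belong to $\mathcal B$. Since $k_0$ is arbitrary, a periodic orbit spends a proportion at least $c\eta^2$ of its time in $\mathcal B$.
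\end{proof}

\subsection{Proof of Theorem \ref{thm:volume}(ii)}\label{ss:diss}

Let $\mathcal S_u$ be the set of invariant probability measures whose entropy equals the integral of $\phi_u$. Define $\mathcal S_s$ in the same way with $\phi_s$. By Ruelle's inequality and the upper semicontinuity of entropy, these sets are compact and convex.

Suppose that they meet. Then they share an ergodic measure. The piece of the spectral decomposition that carries it satisfies $P(-\phi_u)=P(-\phi_s)=0$. It is thus an attractor for both $F$ and $F^{-1}$ \cite[Theorem 4.11]{Bo}. So it is open, and equal to $M$. The potentials $-\phi_u$ and $-\phi_s$ have the same pressure and the same equilibrium state, so they are cohomologous. Hence $|\det D_xF^n|=1$ whenever $F^nx=x$, and $F$ preserves a volume by Livšic's theorem. (This argument also applies to a basic set on a surface with $D=2$.)

The two sets are therefore disjoint. By the Hahn--Banach theorem, there is a smooth $f$ whose integral is at most $-1$ on $\mathcal S_u$ and at least $1$ on $\mathcal S_s$. On the compact set of invariant measures for which $\int f\ge-1/2$, the entropy is at most $\int\phi_u-c$. It follows that $P(sf-\phi_u)<0$ for small $s>0$. Likewise $P(-sf-\phi_s)<0$.

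A Bowen ball of length $m$ has volume at most $Ce^{-S_m\phi_u}$. So $\int e^{sS_mf}\,\mathrm dx\le Ce^{-cm}$, and the same argument applies to $F^{-1}$. By Markov's inequality, the sets $\set{S_mf\ge-1}$ and $F^m\set{S_mf\le1}$ have volume at most $Ce^{-cm}$.

Take $m=\lfloor c'\ell\rfloor$ with $c'$ small, and $\mathcal B=\set{S_mf\ge0}\cup F^m\set{S_mf\le0}$. The $\delta$-neighbourhood of $\mathcal B$ lies in the union of the two sets above. So $\mathcal B$ is covered by $\delta^{-d+c}$ balls of radius $\delta$. For every $x$, one of $x$ and $F^mx$ belongs to $\mathcal B$. Corollary \ref{cor:bottleneck} applies with $c_0=1/2$ and gives the exponent $d+(\sigma-1)(d-c)<\sigma d$. \qed

\subsection{The upper bound in Theorem \ref{thm:weyl}}

Give $E_-^*$ the norm dual to that of $E_u$. Give $E_+^*$ the norm for which the product of the two norms is given by the invariant area. Then $\mathcal F$ multiplies these norms by exactly $e^{-\phi_u}$ and $e^{\phi_u}$. So \eqref{eq:psi} holds with $\psi=\phi_u-\epsilon$, for $\epsilon>0$ small.

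Let $m=\lfloor c\ell\rfloor$ with $c$ small, and $\mathcal B=\set{S_m\phi_u\le m(\chi-\epsilon)}$. Call $a$ \emph{bad} if $\dist(x_a,\mathcal B)\le C\delta$. If $a$ is bad, then $S_m\phi_u\le m(\chi-\epsilon/2)$ on $B(x_a,\delta/2)\cap\Lambda$. By (G3) and \eqref{eq:ahlfors}, there are at most $\delta^{2\eta-D}$ bad indices, for some $\eta>0$.

Let $\mathcal X$ consist of all states of height less than $U_0$, together with the states of height less than $\eta\ell$ whose index $a$ is bad. Then $\#\mathcal X\le Cj^2\delta^{-D}=CW(j)$.

Let $(y_i)$ be the periodic orbit that shadows a given cycle. We have
\[
\sum_i\phi_u(y_i)=\frac1m\sum_iS_m\phi_u(y_i)\ge(\chi-\epsilon)\,\#\set{i:y_i\notin\mathcal B}.
\]
If $y_i\in\mathcal B$, then $\alpha_i\in\mathcal X$ or $u_i\ge\eta\ell$. Therefore
\[
\sum_{u_i\ge U_0}\psi(x_{a_i})\ge(\chi-3\epsilon)n-Cn_{\mathcal X}-C\,\#\set{i:u_i\ge\eta\ell}.
\]
Points (i) and (ii) of Lemma \ref{lem:cycle}, with $A$ large, give $\mathcal G\ge j\big((\chi/2-C\epsilon)n-Cn_{\mathcal X}\big)$. By Proposition \ref{prop:count} and \eqref{eq:ahlfors},
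\[
N_{F,w}(e^{-\tau j})\le C_\tau W(j)\qquad\text{for every }\tau\in(0,h/D).
\]
Since $\rho\to\infty$, we have $C_\tau W(j)<W((1+\epsilon)j)$ for large $j$, by \eqref{eq:scale}. The first claim of Theorem \ref{thm:weyl} follows. \qed

\section{Isolated periodic orbits and random weights}\label{s:weights}

In this section, either $\Lambda$ is a basic set on a surface, or $F$ is a volume-preserving Anosov map. In both cases $D$, $\varphi$ and $\nu$ have been defined in \S\ref{s:gen}.

\subsection{Random periodic orbits}

Let $L\in[\ell^2,2\ell^2]$ be an integer. Let $\nu_L$ be the probability measure on the fixed points of $F^L$ in $\Lambda$ with masses proportional to $e^{S_L\varphi}$. It is invariant under $F$.

\begin{lemma}\label{lem:regular}
For every set $E$ we have $\nu_L(E)\le C\nu(E')$, where $E'$ is the $e^{-cL}$-neighbourhood of $E$. Moreover, fix $\epsilon>0$ and $A>1$. With probability $1-o(1)$, the orbit of a point $x$ drawn from $\nu_L$ is \emph{regular}, in the following sense:
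\begin{enumerate}[label=(\roman*)]
\item the points $F^ix$, $0\le i<L$, are $\delta^{1/2}$-separated;
\item each point $y$ of the orbit satisfies $\nu(B(y,r))\le r^{D-\epsilon}$ for $\delta^A\le r\le\delta^{1/2}$;
\item if an integer $p$ with $\log\ell\ll p\le\ell$ has been given, each such $y$ satisfies $S_p\phi_u(y)\le p(\int\phi_u\,\mathrm d\nu+\epsilon)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Bowen balls for the times $[-L/2,L/2)$ at the fixed points of $F^L$. They are disjoint and have diameter at most $e^{-cL}$. So the first claim follows from (G1) and (G2).

Combining it with (G3), we see that a forward or backward Birkhoff average of $\phi_u$ or $\phi_s$ of length $m\le\ell^{3/2}$ deviates from its mean by a fixed amount with $\nu_L$-probability at most $Ce^{-cm}$. Take the union over the $L$ points of the orbit, and over $m=p$ and $\sqrt\ell\le m\le\ell^{3/2}$. This gives (iii), and also (ii) by \eqref{eq:ball}. When $\nu$ is a volume, (ii) is obvious.

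For (i), by invariance and periodicity it is enough to consider the event $\dist(x,F^kx)\le\delta^{1/2}$ with $1\le k\le L/2$. By the closing lemma, $x$ then lies in the Bowen ball of length $k+\lfloor c\ell\rfloor\le L$ at a fixed point $z$ of $F^k$. The Bowen balls of length $L$ at the fixed points of $F^L$ in this ball are disjoint, and are contained in the ball of doubled radius. So its $\nu_L$-measure is at most $Ce^{S_{k+\lfloor c\ell\rfloor}\varphi(z)}\le C\delta^{c'}e^{S_k\varphi(z)}$, because $\varphi<0$. Summing over $z$ with (G2), we find that (i) fails with probability at most $CL^2\delta^{c'}$.
\end{proof}

\subsection{Isolated families}

\begin{definition}
Let $\gamma_1,\dots,\gamma_Q$ be distinct periodic orbits in $\Lambda$ of minimal period $L=pq$. Mark every $p$th point on each of them, and let $Y$ be the set of marked points. The family is \emph{$(p,r)$-isolated} if, for $y,y'\in Y$ and $0\le m\le p$,
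\[
F^m(B(y,r))\cap B(y',r)\ne\emptyset\quad\Longrightarrow\quad y'=F^my.
\]
In particular, such an intersection forces $m\in\set{0,p}$.
\end{definition}

\begin{lemma}\label{lem:family}
Fix a small $\epsilon>0$. There is a $(p,6\delta)$-isolated family of $Q$ orbits of period $L=p\lceil\ell^2/p\rceil$ in each of the following cases:
\begin{enumerate}[label=(\alph*)]
\item $p=1$ and $Q=\lfloor\delta^{-D+2\epsilon}\rfloor$;
\item $d=2$, $F$ preserves an area, $\log\ell\ll p\ll\ell$ and $Q=\lfloor\delta^{-D}e^{-(h+2\epsilon)p}\rfloor$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal T(y)$ be the $6\delta$-neighbourhood of $\bigcup_{m=0}^pF^m(B(y,6\delta))$. We bound its measure when $y$ lies on a regular orbit. In case (a), Lemma \ref{lem:regular} gives $\nu_L(\mathcal T(y))\le C\delta^{D-\epsilon}$.

In case (b), we have $C^p\delta^2\ll\delta$, so the dynamics may be linearized along the orbit of $y$ for $p$ steps. The $7\delta$-neighbourhood of $F^m(B(y,6\delta))$ lies in a rectangle with unstable side $C\delta J$ and stable side $C\delta$, where $J=e^{S_m\phi_u(y)}$. Choose $m'\le m$ with $e^{S_{m'}\phi_u(y)}\asymp\sqrt J$. Since $F$ preserves an area, $F^{m'-m}$ maps this rectangle into $B(F^{m'}y,C\delta\sqrt J)$. By \eqref{eq:ahlfors}, its $\nu$-measure is at most $C\delta^DJ^{D/2}$. Thus $\nu_L(\mathcal T(y))\le Cp\,\delta^De^{(h+\epsilon)p}$.

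In both cases $QL^2\nu_L(\mathcal T(y))\to0$. Draw $2Q$ orbits independently from $\nu_L$. Keep an orbit if it is regular and if, for each of its points $y$, none of the other orbits meets $\mathcal T(y)$. Each orbit is kept with probability $1-o(1)$, so for some outcome at least $Q$ are kept. The isolation property holds between different orbits by construction. Within one orbit it follows from Lemma \ref{lem:regular}(i), since $C^p\delta\ll\delta^{1/2}$.
\end{proof}

\begin{lemma}\label{lem:visits}
Consider a $(p,5\delta)$-isolated family with $p\ll\ell$, and put $B=\bigcup_{y\in Y}B(y,5\delta)$. Every periodic orbit $\gamma\subset\Lambda$ of minimal period $|\gamma|$ satisfies $\#(\gamma\cap B)\le|\gamma|/p$, with equality only if $\gamma$ is one of the $\gamma_i$.

If $F$ is Anosov, the same holds for the periodic orbits of $F\circ\Phi$, provided that $\Phi$ is $C^1$-close to the identity, is supported in $B$, preserves each of the balls and fixes $Y$.
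\end{lemma}

\begin{proof}
Two consecutive visits to $B$ are at least $p$ steps apart. If all of them are exactly $p$ steps apart, then $\gamma$ visits in order the balls centred at $y,F^py,F^{2p}y,\dots$ for some $y\in Y$. It thus stays within $C^p\delta=o(1)$ of one of the $\gamma_i$, and we conclude by expansivity.
\end{proof}

\subsection{Proof of Theorems \ref{thm:weight}, \ref{thm:volume}(i) and \ref{thm:weyl}}

For a periodic orbit $\gamma$, let $\mathcal P_\gamma$ be the derivative of $F^{|\gamma|}$ at one of its points. Put $w_\gamma=\prod_{x\in\gamma}w(x)$ and
\[
d_\gamma(z)=\exp\Big(-\sum_{m\ge1}\frac{z^m}{m|\det(I-\mathcal P_\gamma^m)|}\Big)=\sum_{b\ge0}c_{\gamma,b}z^b.
\]
As formal series, $d_{F,w}(z)=\prod_\gamma d_\gamma(w_\gamma z^{|\gamma|})$. Hence
\begin{equation}\label{eq:euler}
a_n(F,w)=\sum_{(b_\gamma):\ \sum b_\gamma|\gamma|=n}\ \prod_\gamma c_{\gamma,b_\gamma}w_\gamma^{b_\gamma}.
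\end{equation}

\begin{lemma}\label{lem:local}
If the period $L$ of $\gamma$ and the integer $k$ are large, there is $b\ge k^d/4$ such that $|c_{\gamma,b}|\ge e^{-CLkb}$.
\end{lemma}

\begin{proof}
Let $\kappa_1,\dots,\kappa_d$ be the stable eigenvalues of $\mathcal P_\gamma$ and the inverses of the unstable ones. Let $J$ be its unstable Jacobian. The numbers $|\kappa_i|$ and $1/J$ lie in $[e^{-CL},e^{-cL}]$. Summing geometric series, we get $d_\gamma(z)=\prod_{\beta\in\mathbb N^d}(1-z\kappa^\beta/J)$.

Since $\sum_\beta|\kappa^\beta|/J\le1$, all the $|c_{\gamma,b}|$ are at most $1$. With $R=e^{CLk}$, the function $d_\gamma$ has at least $k^d$ zeros of modulus at most $R^{1/2}$. By Jensen's formula, $\max_{|z|=R}|d_\gamma|\ge R^{k^d/2}$. If we had $|c_{\gamma,b}|\le(2R)^{-b}$ for all $b\ge k^d/4$, this maximum would be at most $2R^{k^d/4}+2$, a contradiction.
\end{proof}

Take a family from Lemma \ref{lem:family}. Apply Lemma \ref{lem:local} to each $\gamma_i$ with $k=\lfloor j/\log j\rfloor$, and call $b_i$ the resulting integer. Put $n=L\sum_ib_i\ge Qk^d/4$.

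Condition on all the variables in \eqref{eq:randomw} except those of index $j$. Then $w=w'+\omega_j\sum_at_{j,a}\theta_a$ with $w'\ge c>0$, and $a_n(F,w)$ is a polynomial of degree at most $n$ in $\#A_j=e^{o(j)}$ variables. For $y\in Y$, choose $a(y)$ with $\dist(y,x_{a(y)})\le\delta$. The function $\theta_{a(y)}$ equals $1$ near $y$ and is supported in $B(y,5\delta)$. Consider the monomial
\[
\prod_{i=1}^Q\ \prod_{y\in Y\cap\gamma_i}t_{j,a(y)}^{b_i},
\]
which has degree $n/p$. To compute its coefficient, we may set the other $t_{j,a}$ to zero. Then $w_\gamma$ has degree at most $\#(\gamma\cap B)$. By Lemma \ref{lem:visits}, a single term of \eqref{eq:euler} contributes, namely the one with $b_{\gamma_i}=b_i$ for all $i$. The coefficient is therefore
\[
\prod_{i=1}^Qc_{\gamma_i,b_i}\Big(\omega_j^{L/p}\prod_{x\in\gamma_i\setminus Y}w'(x)\Big)^{b_i},
\]
and its modulus is at least $\omega_j^{n/p}e^{-o(j)n}$.

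Apply Lemma \ref{lem:poly} with $s=j^{-2}$, and then the Borel--Cantelli lemma. Almost surely, for all large $j$,
\begin{equation}\label{eq:lower}
|a_n|\ge\exp\big(-n(T+o(j))\big),\qquad\text{where }T=|\log\omega_j|/p.
\end{equation}
In the two cases below $T\asymp j$, so Lemma \ref{lem:coefficient} gives
\begin{equation}\label{eq:lowercount}
N_{F,w}(e^{-(1+3\epsilon)T})\ge c\,Q\,(j/\log j)^d.
\end{equation}

In the Gevrey case, use Lemma \ref{lem:family}(a). The right-hand side of \eqref{eq:lowercount} is $j^{d+(\sigma-1)(D-2\epsilon)-o(1)}$. Let $\epsilon\to0$ along a sequence. With Theorem \ref{thm:upper} and \eqref{eq:jez}, this proves Theorems \ref{thm:weight} and \ref{thm:volume}(i).

For Theorem \ref{thm:weyl}, use Lemma \ref{lem:family}(b) with $p=\lceil D\rho(j)/h\rceil$. This is allowed because $\log\ell=\mathcal O(\log\log j)\ll\rho(j)\ll\ell$. By \eqref{eq:scale},
\begin{equation}\label{eq:optimum}
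T\sim\frac hD\cdot\frac je,\qquad Q\ge j^{-D}\big(\mu(j)e^{-(1+C\epsilon)\rho(j)}\big)^D\ge j^{-D}\mu\big((1-C'\epsilon)j/e\big)^D.
\end{equation}
Powers of $\log j$ are $e^{o(\rho(j))}$. So the right-hand side of \eqref{eq:lowercount} is at least $W((1-C\epsilon)j/e)$. This holds for all large $j$, and $\epsilon$ is arbitrary. Hence $\limsup_n(-\log|\lambda_n|)/W^{-1}(n)\le h/D$ almost surely. \qed

\section{Random diffeomorphisms}\label{s:maps}

In this section $M=\Lambda=\T^2$, $w=1$, and we write $a_n(F)=a_n(F,1)$. All the maps we consider lie in a small $C^1$ neighbourhood $\mathcal U$ of $F_0$. The next lemma, proved in Appendix \ref{s:app}, lets us treat $a_n$ as a polynomial.

\begin{lemma}\label{lem:taylor}
Let $(F_s)_{s\in[0,1]}$ be a smooth family in $\mathcal U$. Assume that $|\partial_s^k\partial_x^\beta F_s|\le\omega^kR^{k+|\beta|}$ for $1\le k+|\beta|\le m+1$, where $\omega>0$ and $R\ge1$. Then $|\partial_s^ma_n(F_s)|\le m!\,C^n(C\omega R^3)^m$, where $C$ depends only on $F_0$.
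\end{lemma}

\subsection{Interpolation on periodic orbits}

Until the end of \S\ref{ss:proofmap}, we work in the $\sigma$-Gevrey class. The SRB measure has entropy $\chi_u$, so $D>1$ for every Anosov map of $\T^2$. This allows us to place many periodic points in one cell and still separate them by polynomials.

\begin{lemma}\label{lem:interpolation}
Let $F$ be a smooth Anosov map of $\T^2$ and let $0<\epsilon<(D-1)/3$. For $j$ large, there is an invariant set $\set{y_1,\dots,y_n}$ with $j^{2-3\epsilon}\delta^{-D+\epsilon}\le n\le j^{2\sigma}$, and there are real functions $f_1,\dots,f_n$ on $\T^2$ with entire extensions, such that
\begin{gather*}
|f_i(x)|\le e^{2j}\quad\text{for }|\im x|\le\delta,\qquad\|f_i\|_{C^1(\T^2)}\le e^{o(j)},\\
|f_i(y_i)|\ge e^{-j/8},\qquad|f_i(y_k)|\le e^{-j/2}\quad\text{for }k\ne i.
\end{gather*}
\end{lemma}

\begin{proof}
Put $b=\lfloor j^{1-\epsilon}\rfloor$, $L=\lceil\ell^2\rceil$ and $Q=\lfloor b^2\delta^{-D+\epsilon}/L^3\rfloor$. Draw orbits $\gamma_1,\dots,\gamma_{2Q}$ independently from $\nu_L$. Suppose that the orbits with index other than $i$ have at most $b^2/2$ points in $B(x_a,3\delta)$. We then choose a real polynomial $P_{i,a}$ of degree at most $b$ that vanishes at these points and has maximum modulus $1$ on that disc. The choice depends only on the other orbits.

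Keep $\gamma_i$ if it is regular and if, whenever $y\in\gamma_i$ and $\dist(y,x_a)\le\delta$, the polynomial $P_{i,a}$ is defined and $|P_{i,a}(y)|\ge2e^{-j/8}$. We claim that this happens with probability $1-o(1)$, if the constant $A$ in Lemma \ref{lem:regular} is large.

First, condition on a regular $\gamma_i$ and let $y\in\gamma_i$. The expected number of points of the other orbits in $B(y,4\delta)$ is at most $CQL\delta^{D-\epsilon}\le Cb^2/L^2$. By Markov's inequality, all the required polynomials are defined with probability $1-\mathcal O(1/L)$.

Next, condition on the other orbits. Let $Z$ be the set of points $x$ such that $\dist(x,x_a)\le\delta$ and $|P_{i,a}(x)|<2e^{-j/8}$ for some $a$. Put $r=\delta^A$. By \eqref{eq:remez}, the disc of radius $r$ around such a point contains a point where $|P_{i,a}|\ge(cr^2)^b>2e^{-j/8}$. So $x$ lies within $r$ of the algebraic curve $P_{i,a}^2=4e^{-j/4}$. In a unit disc, the $r$-neighbourhood of a real algebraic curve of degree at most $2b$ has area at most $Cb^2r$ \cite{Wo}. Hence $Z$ is covered by $C\delta^{-2}b^2/r$ discs of radius $r$. Those that meet a regular orbit have $\nu_L$-measure at most $Cr^{D-\epsilon}$. So $\gamma_i$ is regular and meets $Z$ with probability at most $CL\delta^{-2}b^2r^{D-1-\epsilon}$. This tends to $0$ if $A$ is large, and the claim follows.

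For some outcome, at least $Q$ orbits are kept. They are distinct, since $P_{i,a}$ vanishes on the other orbits. Our invariant set is the union of $Q$ of them, so $n=QL$. To a point $y\in\gamma_i$ we attach the $\Z^2$-periodization of
\[
x\mapsto P_{i,a}(x)\exp\big(-j(x-y)\cdot(x-y)/\delta^2\big),\qquad\text{where }\dist(y,x_a)\le\delta.
\]
By the Bernstein--Walsh inequality, $|P_{i,a}(x)|\le(C+C|x-y|/\delta)^b$ on $\mathbb C^2$. Every other point of the invariant set is either a zero of $P_{i,a}$ or at distance at least $\delta$ from $y$. Since $b\ll j$, the four estimates follow.
\end{proof}

\subsection{A sum of squares}

Let $v=(1,0)$.

\begin{lemma}\label{lem:squares}
Fix $c\in(0,1)$. Let $G\in\mathcal U$ extend holomorphically to $\set{|\im x|\le c\delta}$, with $|\im G|\le\delta$ there. Let $\set{y_1,\dots,y_n}$ be invariant under $G$, with $n\le j^{2\sigma}$. Let $f_1,\dots,f_n$ be real on $\T^2$, and holomorphic and bounded by $e^{2j}$ on $\set{|\im x|\le\delta}$. Assume that $|\det(f_i(y_k))|\ge e^{-jn}$. Then there are $k_1,\dots,k_n\in\Z^2$ such that
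\begin{equation}\label{eq:active}
\Big|\partial_{s_1}\cdots\partial_{s_n}a_n\Big(G+\sum_{i=1}^ns_ie^{-|k_i|^{1/\sigma}}e_{k_i}v\Big)\Big|_{s=0}\Big|\ge e^{-C_2jn},
\end{equation}
where $C_2$ depends only on $F_0$, $\sigma$ and $c$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the Dirac mass at $0\in\T^2$. For a smooth map $\tilde G\in\mathcal U$, formula \eqref{eq:newton} reads
\[
a_n(\tilde G)=\frac{(-1)^n}{n!}\sum_{\pi\in\mathfrak S_n}\sgn(\pi)\int_{(\T^2)^n}\prod_i\Delta(x_{\pi(i)}-\tilde Gx_i)\,\mathrm dx.
\]
The map $x\mapsto(x_{\pi(i)}-\tilde Gx_i)_i$ is a local diffeomorphism near its zeros. So these pullbacks are well defined and can be differentiated with respect to $\tilde G$ by the chain rule.

Write $z_i=x_{\pi(i)}-Gx_i$. For a smooth function $\Theta$ on $(\T^2)^n$, put
\[
\mathcal D(\Theta)=\frac{(-1)^n}{n!}\sum_\pi\sgn(\pi)\sum_\iota\int\Theta(x_{\iota(1)},\dots,x_{\iota(n)})\prod_i\big((-\partial_v)^{\#\iota^{-1}(i)}\Delta\big)(z_i)\,\mathrm dx,
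\]
where $\iota$ runs over all maps from $\set{1,\dots,n}$ to itself. Then $\mathcal D$ is a distribution. By Leibniz's rule, for real functions $g_1,\dots,g_n$,
\begin{equation}\label{eq:tensor}
\mathcal D(g_1\otimes\dots\otimes g_n)=\partial_{s_1}\cdots\partial_{s_n}a_n\Big(G+\sum_is_ig_iv\Big)\Big|_{s=0}.
\end{equation}

Let $g(x)=e^{2\pi\mathrm i\,v\cdot x}$ and $\Psi(x_1,\dots,x_n)=\det(f_i(x_k))$. We apply $\mathcal D$ to
\[
\Theta=\Psi(x_1,\dots,x_n)\,\Psi(Gx_1,\dots,Gx_n)\,H^n\prod_ig(x_i)^{-1},\qquad H=\sum_i\big(g(x_i)-g(Gx_i)\big).
\]
This function is symmetric and vanishes when two variables coincide. So only the bijective $\iota$ contribute, and they all give the same term.

Fix $\pi$, and use $z$ as coordinates near a point where $z=0$. There,
\[
H=\sum_i\big(g(Gx_i+z_i)-g(Gx_i)\big)=2\pi\mathrm i\sum_ig(Gx_i)\,v\cdot z_i+\mathcal O(|z|^2).
\]
Thus $H^n$ vanishes to order $n$, and all $n$ derivatives must fall on it. They produce $n!(2\pi\mathrm i)^n\prod_ig(Gx_i)$. At $z=0$ we also have $\prod_ig(Gx_i)=\prod_ig(x_i)$ and $\Psi(Gx_1,\dots,Gx_n)=\sgn(\pi)\Psi(x)$. The signs cancel, and we obtain
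\[
\mathcal D(\Theta)=(-2\pi\mathrm i)^n\,n!\sum_{\pi\in\mathfrak S_n}\ \sum_{x:\,z(x)=0}\frac{\Psi(x)^2}{|\det(\partial z/\partial x)|}.
\]
All the terms of the sum are nonnegative, and one of them has $x=(y_1,\dots,y_n)$. The Jacobians are at most $C^n$. Hence $|\mathcal D(\Theta)|\ge e^{-3jn}$.

On the other hand, $\Theta$ is holomorphic and bounded by $e^{5jn}$ where all the $|\im x_i|$ are at most $c\delta$. Its coefficient on $e_{k_1}\otimes\dots\otimes e_{k_n}$ is therefore at most $e^{6jn}\prod_ie^{-c\delta|k_i|}$, and the expansion converges in $C^\infty$. Since $\delta=j^{1-\sigma}$, we have $\sum_k\exp(|k|^{1/\sigma}-c\delta|k|)\le e^{Cj}$. With \eqref{eq:tensor}, this gives \eqref{eq:active} for some $k_1,\dots,k_n$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:map}}\label{ss:proofmap}

Divide $[-1,1]^2$ into $\lceil e^j\rceil^2$ equal squares. In \eqref{eq:randomF}, replace $t_k$ by the centre of its square if $|k|\le j^\sigma$, and by $0$ otherwise. Call the resulting map $G$. For $|k|\le j^\sigma$ we have $\delta|k|\le|k|^{1/\sigma}$. So $G$ has a holomorphic extension with bounded derivative to a strip of width $c\delta$. After decreasing $c$, it satisfies the first assumption of Lemma \ref{lem:squares}. Conditionally on $G$,
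\[
F=G+\sum_k\eta_ke_k\tau_k,\qquad ce^{-j}e^{-|k|^{1/\sigma}}\le\eta_k\le e^{-j/2}e^{-|k|^{1/\sigma}/2},
\]
where the $\tau_k$ are independent and uniform in $[-1,1]^2$.

Say that $n\le j^{2\sigma}$ is \emph{active} if \eqref{eq:active} holds for some $k_1,\dots,k_n$. This depends only on $G$. Fix $G$, an active $n$ and such $k_i$. We approximate $a_n(F)$ by a polynomial in two steps.

First, set $\tau_k=0$ for all $k\notin\set{k_1,\dots,k_n}$ with $|k|^{1/\sigma}>j^{2\sigma+2}$. By Lemma \ref{lem:taylor} with $m=1$, this changes $a_n$ by at most $C^n\exp(-j^{2\sigma+2}/4)$. There remain $j^{\mathcal O(1)}$ variables.

Second, replace $a_n$ by its Taylor polynomial $P(\tau)$ at $0$ of degree less than $m=n\lceil\sqrt j\rceil$. Lemma \ref{lem:taylor} applies along segments from $0$, with $\omega=e^{-j/2}$ and $R=Cm^C=j^{\mathcal O(1)}$. The total error from the two steps is at most $\exp(-nj^{3/2}/4)$.

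By \eqref{eq:active}, $P$ has a coefficient of modulus at least $e^{-C_2jn}(ce^{-j})^n/n!\ge e^{-Cjn}$. Apply Lemma \ref{lem:poly} with $s=j^{-2\sigma-2}$. The loss is $\exp(\mathcal O(m\log j))=e^{o(j)n}$. So, with conditional probability at least $1-s$,
\begin{equation}\label{eq:large}
|a_n(F)|\ge e^{-C_3jn},
\end{equation}
where $C_3$ is deterministic. By a union bound and the Borel--Cantelli lemma, almost surely \eqref{eq:large} holds for all large $j$ and all active $n$.

Fix such an $F$ and a small $\epsilon>0$, and apply Lemma \ref{lem:interpolation} to $F$. We have $\|F-G\|_{C^0}\le Ce^{-j/2}$. By the closing lemma, moving the $y_i$ by at most $Ce^{-j/2}$ produces a $G$-invariant set $\set{y_i'}$. The matrix $(f_i(y_k'))$ has diagonal entries of modulus at least $e^{-j/8}/2$, and its other entries are at most $e^{-j/3}$. Since $n\le j^{2\sigma}$, its determinant has modulus at least $e^{-jn}$. By Lemma \ref{lem:squares}, $n$ is active.

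Now \eqref{eq:large} and Lemma \ref{lem:coefficient} give, for all large $j$,
\[
N_{F,1}(e^{-3C_3j})\ge cj^{2-3\epsilon+(\sigma-1)(D-\epsilon)}.
\]
As $\epsilon$ is arbitrary, this and Theorem \ref{thm:upper} prove the result. \qed

\subsection{Proof of Theorem \ref{thm:weylmap}}\label{ss:ham}

We first define $\Phi$. For $j\ge j_0$, let $\Phi_j$ be the time-one map of the Hamiltonian
\[
H_j=\omega_j\sum_{a\in A_j}\sum_{|\beta|\le2}t_{j,a,\beta}\,(x-x_a)^\beta\,\theta_a(x),
\]
where the $t_{j,a,\beta}$ are independent and uniform in $[-1,1]$. Put $\Phi=\lim_{J\to\infty}\Phi_J\circ\dots\circ\Phi_{j_0}$. By Lemma \ref{lem:flow}, $\Phi$ and all the partial compositions are $\mathcal C^\mu$ with uniform constants, and they are close to the identity when $j_0$ is large.

Write $\Phi=\Phi_{>j}\circ\Phi_j\circ\Phi_{<j}$ and $G=\Phi_{<j}\circ F_0\circ\Phi_{>j}$. The map $G$ is independent of $t=(t_{j,a,\beta})_{a,\beta}$. Moreover $F$ is smoothly conjugate to $G\circ\Phi_j$, and $\|F-G\|_{C^0}\le e^{-j}$.

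Let $1\le n\le\delta^{-2}$. By Lemmas \ref{lem:flow} and \ref{lem:taylor} with $m=n$, the function $t\mapsto a_n(G\circ\Phi_j)$ is within $(\omega_je^{o(j)})^n\le\omega_j^{n/2}$ of a polynomial of degree less than $n$. Apply Lemma \ref{lem:poly} conditionally on $G$, with $s=\delta^2j^{-2}$, and then the Borel--Cantelli lemma. Almost surely, for all large $j$ and all such $n$,
\begin{equation}\label{eq:sup}
|a_n(F)|\ge e^{-o(j)n}\sup_t|a_n(G\circ\Phi_j)|-2\omega_j^{n/2}.
\end{equation}

Fix such a realization and a small $\epsilon>0$. Put $h=h(F)$ and $p=\lceil2\rho(j)/h\rceil$. Lemma \ref{lem:family}(b) gives a $(p,6\delta)$-isolated family for $F$. Since $C^pe^{-j}\ll\delta$, the closing lemma turns it into a $(p,5\delta)$-isolated family $\gamma_1,\dots,\gamma_Q$ for $G$, of the same period $L=pq$. Let $Y$ be its set of marked points, and take $n=QL=p\,\#Y\le\delta^{-2}$.

For $y\in Y$, let $\mathfrak q_y$ be the quadratic form whose Hamiltonian vector field is the identity on $E_u(y)$ and minus the identity on $E_s(y)$. These directions are those of $G$. With $a(y)$ as in \S\ref{s:weights}, put $H_y=\eta\,\theta_{a(y)}(x)\,\mathfrak q_y(x-y)$, where $\eta=c\omega_j$. If $c$ is small, then for every $I\subset Y$ the function $\sum_{y\in I}H_y$ is a possible value of $H_j$. Let $\Phi^I$ be its time-one map, and consider
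\[
\Sigma=\sum_{I\subset Y}(-1)^{\#I}a_n(G\circ\Phi^I).
\]

Expand each $a_n$ by \eqref{eq:euler}. Group the terms according to the set $Y'$ of those $y$ for which $B(y,5\delta)$ is visited by an orbit with $b_\gamma>0$. The sum of a group depends on $I$ only through $I\cap Y'$. So only the group $Y'=Y$ survives in $\Sigma$. By Lemma \ref{lem:visits}, this group has a single term, in which each $\gamma_i$ appears once.

Let $J_i\in[e^{cL},e^{CL}]$ be the unstable Jacobian of $G^L$ on $\gamma_i$. If $\#(I\cap\gamma_i)=k$, composing with $\Phi^I$ multiplies the unstable and stable eigenvalues of $\mathcal P_{\gamma_i}$ by $e^{k\eta}$ and $e^{-k\eta}$. Hence
\[
-c_{\gamma_i,1}=\frac1{|\det(I-\mathcal P_{\gamma_i})|}=\sum_{l\ge1}r_{i,l}e^{-lk\eta},\qquad r_{i,1}=J_i^{-1},\quad|r_{i,l}|\le lJ_i^{-l},
\]
where the $r_{i,l}$ do not depend on $k$. It follows that
\[
|\Sigma|=\prod_{i=1}^Q\Big|\sum_{l\ge1}r_{i,l}(1-e^{-l\eta})^q\Big|.
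\]
We have $1-e^{-l\eta}\le l(1-e^{-\eta})$. Since $J_i\ge e^{cpq}$ and $p\to\infty$, we also have $\sum_{l\ge2}l^{q+1}J_i^{1-l}\le1/2$. So the term $l=1$ dominates, and $|\Sigma|\ge e^{-Cn}\omega_j^{n/p}$.

The supremum in \eqref{eq:sup} is at least $2^{-n}|\Sigma|$. Thus $a_n(F)$ satisfies \eqref{eq:lower}. By Lemma \ref{lem:coefficient} and \eqref{eq:optimum} with $D=2$,
\[
N_{F,1}\big(e^{-(1+C\epsilon)hj/(2e)}\big)\ge cj^{-2}\mu\big((1-C\epsilon)j/e\big)^2\ge\mu\big((1-2C\epsilon)j/e\big)^2.
\]
The last inequality uses $\log j\ll\rho(j)$. Hence $\limsup_n(-\log|\lambda_n|)/\mu^{-1}(\sqrt n)\le h/2$. The opposite bound is part of Theorem \ref{thm:weyl}. \qed

\appendix

\section{Derivative estimates}\label{s:app}

The proofs below use the same device. An expression that involves finitely many derivatives at a point is unchanged when the data are replaced by their Taylor polynomials, and it can then be bounded by Cauchy's inequalities.

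Put $r_k=ck/\mu(k)$ with $c$ small. Since $\mu(l)/l$ is increasing and $\mu(l)=e^{o(l)}$, the following bounds hold uniformly in $k$ and in the base point.
\begin{enumerate}[label=(T\arabic*)]
\item The Taylor polynomials of degree at most $k+1$ of a $\mathcal C^\mu$ function are bounded in $C^2$ on the complex ball of radius $r_k$.
\item If $k\ge j$, the Taylor polynomial of degree $k$ of a function satisfying \eqref{eq:cutoff} is bounded by $e^{C\mu(k)r}$ on the complex ball of radius $r$. This is at most $C^k$ when $r=\mathcal O(r_k)$.
\end{enumerate}

\begin{proof}[Proof of Lemma \ref{lem:phase}]
Let $R=\max(|\xi|,|\xi'|)\ge cKe^U$. Write the integrand as $ge^{\mathrm iRf}$, where $f=(\xi'\cdot Fx-\xi\cdot x)/R$. The support of $g$ has diameter $\mathcal O(\delta)$. So \eqref{eq:jump} gives a unit vector $v$ such that $\partial_vf\ge\kappa/2$ there. We integrate by parts $k\ge j$ times:
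\[
|\mathsf L(\alpha,\alpha')|\le CR^{-k}\sup\Big|\Big(\partial_v\circ\frac1{\partial_vf}\Big)^kg\Big|.
\]
At a given point, replace $F$, $w$ and the cut-off functions by their Taylor polynomials, of degree $k+1$ for $F$ and $k$ for the others. Take $c$ small in terms of $\kappa$. By (T1) and (T2), we then have $|\partial_vf|\ge\kappa/4$ and $|g|\le C^k$ on the complex ball of radius $r_k$. Apply Cauchy's inequality $k$ times, reducing the radius by $r_k/(2k)$ each time. The supremum is at most $(Ck/r_k)^k\le(C\mu(k))^k$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:taylor}]
Fix $s_0$ and a periodic sequence $(y_i)_{i\in\Z/k\Z}$ with $F_{s_0}y_i=y_{i+1}$. Let $P_i(s,x)$ be the Taylor polynomial of degree $m+1$ of $F_s(x)$ at $(s_0,y_i)$. On the complex domain $|x-y_i|\le cR^{-2}$, $|s-s_0|\le c^2/(\omega R^3)$, we have
\[
|D_xP_i(s,x)-D_{y_i}F_{s_0}|\le Cc,\qquad|P_i(s,y_i)-y_{i+1}|\le Cc^2R^{-2}.
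\]
By hyperbolicity, the operator $(v_i)\mapsto(v_{i+1}-D_{y_i}F_{s_0}v_i)$ has an inverse that is uniformly bounded for the supremum norm. If $c$ is small, the contraction principle gives a solution of $x_{i+1}=P_i(s,x_i)$ in this domain, holomorphic in $s$.

The matrices $D_xP_i(s,x_i)$ still satisfy uniform cone conditions. So the eigenvalues of their product $\mathcal P(s)$ stay away from the unit circle, and $1/\det(I-\mathcal P(s))$ is holomorphic and uniformly bounded. Up to sign, it has the same jet of order $m$ at $s_0$ as the corresponding term of \eqref{eq:det}.

There are at most $C^k$ such terms. By \eqref{eq:newton}, $a_n(F_s)$ has the same jet of order $m$ at $s_0$ as a holomorphic function bounded by $C^n$ on the disc of radius $c^2/(\omega R^3)$. Cauchy's inequality ends the proof.
\end{proof}

\begin{lemma}\label{lem:flow}
In the notation of \S\ref{ss:ham}, the finite or infinite compositions of consecutive $\Phi_i$ are $\mathcal C^\mu$ with uniform constants. They tend to the identity in $C^\infty$ as $j_0\to\infty$. If $\Phi_j^s$ is the flow of $H_j$ and $m\le\delta^{-2}$, the family $G\circ\Phi_j^s$ satisfies the assumption of Lemma \ref{lem:taylor} with $\omega=\omega_j$ and $R=e^{o(j)}$.
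\end{lemma}

\begin{proof}
By \eqref{eq:amplitude} and $\mu(k+1)^{k+1}\le C^k\mu(k)^k$, the Hamiltonian vector fields of the $e^{\sqrt i}H_i$ are $\mathcal C^\mu$ with uniform constants. A composition is the flow of a time-dependent vector field. Along a trajectory, replace this field by its Taylor polynomial of degree $k$. This does not change the jet of order $k$ of the flow. By (T1), on the complex balls of radius $r_k$ the new field has a Lipschitz constant whose time integral is at most $C\sum_ie^{-\sqrt i}$. By Grönwall's lemma, its flow is defined and bounded on a ball of radius $r_k/C$. Cauchy's inequality bounds the derivatives of order $k$ by $(C\mu(k))^k$. The statements on convergence hold in $C^0$, and hence in $C^\infty$ by interpolation.

For the last claim, put $R_1=C\mu(m+j+2)$. By \eqref{eq:cutoff}, the Taylor polynomial of degree $m+1$ of the Hamiltonian field of $H_j/\omega_j$ is bounded by $CR_1$ on a complex ball of radius $1/R_1$. Its flow is thus defined on half of this ball for complex times up to $cR_1^{-2}$. Write $G\circ\Phi_j^s=G\circ\Phi_j^{s-s_0}\circ\Phi_j^{s_0}$, and apply (T1) to the outer factors. Cauchy's inequality gives the required bounds with $R=CmR_1^2$. By \eqref{eq:scale}, $\log R\le(\log j)^{\mathcal O(1)}$.
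\end{proof}

\end{document}
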